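\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}

\title{Subquadratic Linear Algebra for Kernel and Distance Matrices\\ in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study matrix-vector products with the Gaussian kernel matrix $K$ and the Euclidean distance matrix of $n$ arbitrary points in $\R^d$. In high dimension, the best known algorithms reach accuracy $\eps$ with about $1/\eps$ operations per point, by means of coresets. They therefore offer nothing over brute force at $\eps=1/n$, which is the accuracy that linear algebra with $K$ typically needs. We break this barrier. Our algorithm runs in time $\tO(nd/\eps^{\alpha})$, where $\alpha=2(w-1)/(w+1)$ and $w$ is the matrix multiplication constant. Any subcubic matrix multiplication algorithm gives $\alpha<1$, and the latest bound gives $\alpha<0.77$. As a consequence, we compute $Kz$ to error $\eps\|z\|_2$ in time $\tO(n^{1.77}d/\eps^{0.77})$ for every dataset and every vector $z$. A subquadratic bound for this problem was previously known only under a sparsity assumption on $K$. We also obtain a truly subquadratic worst-case algorithm for kernel ridge regression with constant regularization and constant relative error. The main idea is a correction step which squares the error of a random feature approximation while keeping a form that can be applied by fast matrix multiplication.
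\end{abstract}

\section{Introduction}

Let $X=\{x_1,\ldots,x_n\}\subset\R^d$. Two matrices built from the pairwise distances of $X$ occur throughout data analysis:
\[
A_{i,j}=\|x_i-x_j\|_2 \qquad\text{and}\qquad K_{i,j}=e^{-\|x_i-x_j\|_2^2}.
\]
The Euclidean distance matrix $A$ is the input of multidimensional scaling and of many clustering methods. The Gaussian kernel matrix $K$ underlies kernel density estimation (KDE), kernel ridge regression and Gaussian processes. Each has $n^2$ entries but is described by $nd$ numbers, and most algorithms touch it only through products with vectors.

Indyk and Silwal \cite{IS22} showed that such products can be computed exactly, in time nearly linear in $n$, for $\ell_1$ and several other distance functions. Their exact method does not reach $\ell_2$, for which they give an approximation with query time $\tO(n/\eps^2)$. The Gaussian kernel is in a similar position. To compute every coordinate of $Kz$ to within $\eps\|z\|_1$, sampling and random features spend $1/\eps^2$ operations per point, and coresets spend about $1/\eps$ \cite{PT20}. Coresets cannot be made smaller \cite{PT20}, and Alman and Guan \cite{AG24} raise the possibility that time $n/\eps$ is optimal in high dimension.

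This bound stops just short of what linear algebra needs. An error of $\eps\|z\|_1$ in each coordinate can amount to $\eps n\|z\|_2$ in Euclidean norm, whereas the average eigenvalue of $K$ is $1$. To resolve $K$ at the scale of its own diagonal we need $\eps$ below $1/n$, and there $n/\eps$ is quadratic. This leads to the question we study:
\begin{quote}
\textit{Can kernel and distance matrices of high-dimensional points be applied in time polynomially smaller than $n/\eps$, with no assumption on the points or on the vector?}
\end{quote}
We answer it affirmatively. Our contributions are:
\begin{enumerate}
\item a matrix-vector algorithm for the Gaussian kernel which beats the coreset bound in every dimension,
\item the same speedup for the Euclidean distance matrix and for other radial kernels, and
\item a truly subquadratic solver for regularized kernel linear systems.
\end{enumerate}

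\subsection{Our Results}

Fix a constant $w\in[2,3)$ such that two real $N\times N$ matrices can be multiplied in $O(N^w)$ arithmetic operations, and put
\[
\alpha=\frac{2(w-1)}{w+1}\in\Big[\frac23,1\Big).
\]
Strassen's algorithm \cite{Str69} gives $\alpha<0.95$, and $w=2.373$ \cite{AW21} gives $\alpha<0.815$. The recent bound of $9/4$ on the matrix multiplication exponent \cite{OAI26} allows any $\alpha>10/13$, and we quote numerical bounds with $\alpha=0.77$. Only these numbers depend on \cite{OAI26}.

\begin{quote}
\textit{1. Matrix-vector queries for the Gaussian kernel, faster than coresets.}
\end{quote}

\begin{theorem}\label{thm:gauss}
Given any $X\subset\R^d$ of size $n$, any $z\in\R^n$ and $\eps\in(0,1/2]$, we can compute a vector $y$ which satisfies
\[
\|y-Kz\|_\infty\le\eps\|z\|_1
\]
with high probability, in time $\tO(nd\,\eps^{-\alpha})$.
\end{theorem}

There is no restriction on the diameter of $X$, so the theorem covers every bandwidth. It also covers separate query and data points: take their union and give the queries weight zero. Thus it solves batch KDE, and for $d=n^{o(1)}$ it is truly subquadratic whenever $\eps\ge n^{-\beta}$ with $\beta<1.3$. The previous range was $\beta<1$; see Table~1 of \cite{AG24}. If $1/\eps$ is a sufficiently small power of $n$, the exponent $\alpha$ can be brought arbitrarily close to $2/3$ (Remark~\ref{rem:rect}).

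Since $\|\cdot\|_2\le\sqrt n\|\cdot\|_\infty$ and $\|z\|_1\le\sqrt n\|z\|_2$, running the algorithm with accuracy $\eps/n$ gives the following.

\begin{corollary}\label{cor:l2}
We can compute $y$ with $\|y-Kz\|_2\le\eps\|z\|_2$, with high probability, in time $\tO(n^{1+\alpha}d\,\eps^{-\alpha})$.
\end{corollary}

This problem was posed by Indyk, Kapralov, Sheth and Wagner \cite{IKSW25}. They solve it in time $\tO(n^{1.89}d/\eps^2)$ under an assumption which forces the entries of $K$ to sum to $O(n)$. Corollary~\ref{cor:l2} needs no assumption and is faster.

\begin{quote}
\textit{2. The same speedup for Euclidean distances and other radial kernels.}
\end{quote}

For distances the natural error is relative. Let $|z|$ be the vector of absolute values of $z$.

\begin{theorem}\label{thm:dist}
Let $A_{i,j}=\|x_i-x_j\|_2$. Given $z\in\R^n$ and $\eps\in(0,1/2]$, in time $\tO(nd\,\eps^{-\alpha})$ we can compute $y$ such that, with high probability,
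\[
|y_i-(Az)_i|\le\eps\,(A|z|)_i\qquad\text{for all } i\in[n].
\]
\end{theorem}

For nonnegative $z$ this is a $(1\pm\eps)$ approximation of every coordinate. No exponent below $1$ is possible for the $\ell_\infty$ metric unless the Orthogonal Vectors conjecture fails (Proposition~\ref{prop:linf}). Theorem~\ref{thm:radial} extends Theorem~\ref{thm:gauss} to the radial kernels which are positive definite in all dimensions, such as the Laplacian and Cauchy kernels.

\begin{quote}
\textit{3. Kernel linear systems at essentially the cost of one query.}
\end{quote}

\begin{theorem}\label{thm:solve}
Let $M=K+\lambda I$, where $0<\lambda\le n$, and let $\xi\in(0,1/2]$ satisfy $\lambda\xi\ge1/n$. Given $b\in\R^n$, we can compute $v$ such that, with high probability,
\[
\|v-M^{-1}b\|_M\le\xi\,\|M^{-1}b\|_M,
\]
in time $n^{1+o(1)}d\,\big(n/(\lambda\xi)\big)^{\alpha}$.
\end{theorem}

This is the system solved in kernel ridge regression and in Gaussian process regression, where $\lambda$ is the noise variance. For constant $\lambda$ and $\xi$ the time is $O(n^{1.77}d)$. To our knowledge, no truly subquadratic worst-case bound was known in high dimension. Table~\ref{tab:results} summarizes our results.

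\begin{table}[ht]
\centering
{\renewcommand{\arraystretch}{1.35}\small
\begin{tabular}{c|c|c|c}
Problem & Error & Runtime & Prior Work\\\hline
$Kz$, batch KDE & $\eps\|z\|_1$ in $\ell_\infty$ & $\tO(nd/\eps^{0.77})$ & $\tO(nd/\eps)$, given a coreset \cite{PT20}\\
$Kz$ & $\eps\|z\|_2$ in $\ell_2$ & $\tO(n^{1.77}d/\eps^{0.77})$ & $\tO(n^{1.89}d/\eps^2)$ if $\sum K_{i,j}=O(n)$ \cite{IKSW25}\\
$Az$ & $\eps A|z|$, entrywise & $\tO(nd/\eps^{0.77})$ & $\tO(n/\eps^2)$ after preprocessing \cite{IS22}\\
$(K+I)^{-1}b$ & constant, relative & $O(n^{1.77}d)$ & at least quadratic in the worst case
\end{tabular}}
\caption{Our bounds and the closest earlier ones.}
\label{tab:results}
\end{table}

\paragraph{Notation.}
Unmarked vector norms are Euclidean, and $\|v\|_M=(v^TMv)^{1/2}$. The entrywise product of matrices or vectors is written $\circ$, and $G^{\circ k}$ is the entrywise $k$th power, with $G^{\circ0}$ the all-ones matrix. The largest absolute value of an entry of $G$ is $\|G\|_{\max}$. The notation $\tO$ hides powers of $\log n$. ``With high probability'' means with probability at least $1-n^{-c}$ for any desired constant $c$, for each fixed input. We assume that $n$ is larger than a suitable constant. We count operations on real numbers, including floors and elementary functions, at unit cost.

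\subsection{Related Works}

\paragraph{Kernel Sums with Additive Error.}
The fast Gauss transform \cite{GS91} reaches high accuracy at a cost exponential in $d$. Polynomial approximation of the kernel \cite{ACSS20,AA22} gives almost linear time and inverse polynomial error when $d=O(\log n)$ and the squared diameter is $o(\log n)$. Without such restrictions, the available tools are sampling, random features \cite{RR07,MSW26} and coresets \cite{PT20}. In the other direction, for every $q>0$ there is a $C$ such that accuracy $n^{-C}$ conditionally requires time $n^{2-q}$ \cite{BIS17,AA22,AG24}. These bounds are stated under the Strong Exponential Time Hypothesis, refutations of which were announced in 2026 (see \cite{CIMY26}). The reductions pass through Orthogonal Vectors, whose conjectured hardness is, as far as we know, still open.

\paragraph{Kernel Sums with Relative Error.}
Hashing-based KDE data structures \cite{CS17,CKNS20} give subquadratic products $Kz$ for nonnegative $z$ \cite{BIMW21,SSX25}. They are designed for small kernel values, and their dependence on the relative error is at least $1/\eps^2$. For smooth kernels this was lowered to $1/\eps$ using discrepancy \cite{CKW24}. Sums of distances in a general metric can be estimated with $\tO(n/\eps^2)$ distance computations \cite{CCK15}. The $\ell_2$ algorithm of \cite{IS22} applies one fixed matrix which approximates $A$ entrywise. Our guarantee is weaker in that it holds for each query with high probability, and our bound has a factor $d$ in every query.

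\paragraph{Kernel Linear Systems.}
Sketching and Nystr\"om methods \cite{MM17,ACW17,AKK20} have a cost governed by the statistical dimension $\operatorname{tr}(K(K+\lambda I)^{-1})$. For constant $\lambda$ this can be $\Omega(n)$, and then they are not subquadratic. Recursive preconditioning with Chebyshev polynomials goes back to \cite{ST14}, and a chain of regularized systems is used for dense matrices in \cite{DS25}. Section~\ref{sec:apps} adapts this scheme to noisy products.

\paragraph{Origins of the Techniques.}
Our features are a simple case of the recursive tensor sketches of Ahle et al.\ \cite{AKK20}, built from the random products of Kar and Karnick \cite{KK12}. Evaluating a polynomial at many points by splitting its monomials in two and multiplying matrices is also known \cite{NZ04}, and fast matrix multiplication has been used for closest pair problems \cite{Val15,ACW16}. Sampling only the residual of an approximation is the method of control variates, as in \cite{MMMW21}. The new ingredient is the correction in Lemma~\ref{lem:correct}, which allows these tools to be combined. Algebraically it is one step of Newton's iteration for inverting a power series. Its error is a product of two errors, as for doubly robust estimators in statistics \cite{RRZ94}.

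\section{Faster Matrix-Vector Queries for Powers of Inner Products}\label{sec:core}

All our results reduce to the following theorem on polynomial kernels.

\begin{theorem}\label{thm:core}
Let $u_1,\ldots,u_n,v_1,\ldots,v_n\in\R^d$ have norm at most $1$, and let $G_{i,j}=\ip{u_i}{v_j}$. Given an integer $k\ge1$, a vector $z$ and $\eps\in(0,1/2]$, we can compute $y$ with $\|y-G^{\circ k}z\|_\infty\le\eps\|z\|_1$, with high probability, in time $O(k^5nd\,\eps^{-\alpha}\log^{10}n)$.
\end{theorem}

The plan is as follows, ignoring $k$, $d$ and logarithms. With $r$ random features we can approximate every power $G^{\circ t}$ to entrywise error $1/\sqrt r$. These powers obey a recurrence whose coefficient, the matrix $G$, is known exactly and has rank at most $d$. We measure how far the approximations are from obeying the recurrence and subtract an estimate of the effect, which lowers the error to $1/r$. The corrected matrix has rank about $r^2$, but it consists of entrywise products of two rank $r$ matrices, so it can be applied in $r^{w-1}$ operations per point. Finally, we estimate the remaining error from $m$ sampled columns. This gives error $1/(r\sqrt m)$ at cost $r^{w-1}+m$ per point, and balancing the two costs gives $\eps^{-\alpha}$.

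Let $\ell=c\ln n$ for a large constant $c\ge10$, and set
\[
R=\eps^{-2/(w+1)},\qquad r=\lceil169\,k^2\ell^5R\rceil,\qquad m=\lceil2\ell R^{w-1}\rceil,\qquad \eta=\frac1{k\sqrt R}.
\]
Note that $R\le R^{w-1}=\eps^{-\alpha}$. If $r>n$, then computing $G^{\circ k}z$ directly meets the time bound. So we assume $r\le n$, and in particular $k\le n$.

\begin{algorithm}[H]
\caption{Preprocessing}\label{alg:pre}
\begin{algorithmic}[1]
\State \textbf{Input:} the $2n$ vectors $u_i,v_j$
\State $\psi_0(u)\gets(1,0,\ldots,0)\in\R^r$ for every input vector $u$
\For{$t=1,\ldots,k$}
\State Draw $\Gamma_t\in\{\pm1\}^{r\times r}$ and $\Theta_t\in\{\pm1\}^{r\times d}$ with independent uniform entries
\State $\psi_t(u)\gets r^{-1/2}\,(\Gamma_t\psi_{t-1}(u))\circ(\Theta_tu)$ for every input vector $u$
\EndFor
\end{algorithmic}
\end{algorithm}

The features define the following $n\times n$ matrices, none of which is ever formed:
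\begin{equation}\label{eq:H}
(L_t)_{i,j}=\ip{\psi_t(u_i)}{\psi_t(v_j)},\qquad
E_t=G\circ L_{t-1}-L_t,\qquad
H=L_k+\sum_{t=1}^kL_{k-t}\circ E_t .
\end{equation}
Here $L_0$ is the all-ones matrix and $L_t$ approximates $G^{\circ t}$. The matrix $E_t$ is the defect in the recurrence, and $H$ is the corrected approximation of $G^{\circ k}$.

\begin{algorithm}[H]
\caption{Matrix-vector query for $G^{\circ k}$}\label{alg:query}
\begin{algorithmic}[1]
\State \textbf{Input:} $z\in\R^n\setminus\{0\}$ and the features from Algorithm~\ref{alg:pre}
\State Draw $j_1,\ldots,j_m\in[n]$ independently, with $\Pr[j_s=j]=|z_j|/\|z\|_1$
\State $z'\gets\frac{\|z\|_1}{m}\sum_{s=1}^m\operatorname{sign}(z_{j_s})\,e_{j_s}$, where $e_j$ is the $j$th standard basis vector
\State Compute $G^{\circ k}z'$ directly from the sampled columns
\State Compute $H(z-z')$ using Lemma~\ref{lem:apply}
\State \Return $y=G^{\circ k}z'+H(z-z')$
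\end{algorithmic}
\end{algorithm}

We begin by showing that the defects are small.

\begin{lemma}\label{lem:sketch}
With high probability, $\|E_t\|_{\max}\le\eta$ for all $t\in[k]$.
\end{lemma}
\begin{proof}
Let $\mathcal E_t$ be the event that for all input vectors $u,v$, possibly equal,
\[
\big|\ip{\psi_t(u)}{\psi_t(v)}-\ip{\psi_{t-1}(u)}{\psi_{t-1}(v)}\ip uv\big|\le\eta .
\]
Fix the randomness of the first $t-1$ rounds and suppose that $\mathcal E_1,\ldots,\mathcal E_{t-1}$ hold. Taking $u=v$ in these events gives $\|\psi_{t-1}(u)\|^2\le1+k\eta\le2$ for every $u$.

Fix $u,v$ and write $p=\psi_{t-1}(u)$ and $p'=\psi_{t-1}(v)$. Then $\ip{\psi_t(u)}{\psi_t(v)}$ is the average of $r$ independent copies of
\[
Z=\ip ap\ip a{p'}\ip bu\ip bv,
\]
where $a$ and $b$ are independent uniform sign vectors. We have $\E Z=\ip p{p'}\ip uv$. Since $\E\ip ap^4\le3\|p\|^4$, the Cauchy--Schwarz inequality gives $\E Z^2\le36$.

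By Hoeffding's inequality, $|\ip ap|\le\sqrt{2\ell}\,\|p\|$ except with probability $2e^{-\ell}$, and likewise for the other three factors. Hence $|Z|\le8\ell^2$ except with probability $8e^{-\ell}$. Let $Z'$ equal $Z$ when $|Z|\le8\ell^2$ and $0$ otherwise. Then
\[
|\E Z-\E Z'|\le6\sqrt{8e^{-\ell}}\le r^{-1/2}.
\]
Again by Hoeffding's inequality, the average of $r$ copies of $Z'$ is within $8\ell^2\sqrt{2\ell/r}$ of $\E Z'$ except with probability $2e^{-\ell}$. So, except with probability $(8r+2)e^{-\ell}$, the average of the copies of $Z$ is within $13\ell^{5/2}/\sqrt r\le\eta$ of $\E Z$. A union bound over the at most $4n^2$ pairs and the $k$ rounds bounds the total failure probability by $40n^{4-c}$.
\end{proof}

The next lemma is the key step: the correction squares the error.

\begin{lemma}\label{lem:correct}
If $\|E_t\|_{\max}\le\eta$ for all $t\in[k]$, then $\|G^{\circ k}-H\|_{\max}\le(k\eta)^2=1/R$.
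\end{lemma}
\begin{proof}
By the definition of $E_s$, we have $G^{\circ s}-L_s=G\circ(G^{\circ(s-1)}-L_{s-1})+E_s$. Since $G^{\circ0}=L_0$, induction gives
\begin{equation}\label{eq:tele}
G^{\circ s}-L_s=\sum_{t=1}^sG^{\circ(s-t)}\circ E_t .
\end{equation}
As $\|G\|_{\max}\le1$, it follows that $\|G^{\circ s}-L_s\|_{\max}\le k\eta$ for all $0\le s\le k$. Now combine \eqref{eq:tele} for $s=k$ with the definition of $H$:
\[
G^{\circ k}-H=\sum_{t=1}^k\big(G^{\circ(k-t)}-L_{k-t}\big)\circ E_t .
\]
Each of the $k$ terms has entries of absolute value at most $k\eta\cdot\eta$.
\end{proof}

\begin{lemma}\label{lem:apply}
Algorithm~\ref{alg:pre} takes time $O(kd\,nr^{w-1})$. Afterwards, $Hz$ can be computed exactly, for any $z$, in time $O(kd\,nr^{w-1})$.
\end{lemma}
\begin{proof}
Since $r\le n$, cutting into square blocks lets us multiply an $n\times r$ matrix by an $r\times r$ matrix, or an $r\times n$ matrix by an $n\times r$ matrix, in time $O(nr^{w-1})$. Let $U_t,V_t\in\R^{n\times r}$ have rows $\psi_t(u_i)$ and $\psi_t(v_j)$ respectively. Round $t$ of Algorithm~\ref{alg:pre} computes $U_{t-1}\Gamma_t^T$ and $V_{t-1}\Gamma_t^T$ and does $O(nrd)$ further work. This proves the first claim.

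By \eqref{eq:H}, $H$ is a signed sum of $2k+1$ matrices of the form $L_a\circ L_b$ or $G\circ L_a\circ L_b$, where we write $L_k=L_k\circ L_0$. For the first form,
\[
\big((L_a\circ L_b)z\big)_i=\sum_jz_j\ip{\psi_a(u_i)}{\psi_a(v_j)}\ip{\psi_b(v_j)}{\psi_b(u_i)}=\psi_a(u_i)^T\,W\,\psi_b(u_i),
\]
where $W=V_a^T\diag(z)V_b\in\R^{r\times r}$. We compute $W$, then $U_aW$, and then the inner product of each row of $U_aW$ with the same row of $U_b$. This takes time $O(nr^{w-1})$. For the second form, let $u^{(h)},v^{(h)}\in\R^n$ list the $h$th coordinates of the $u_i$ and of the $v_j$. Then
\[
(G\circ L_a\circ L_b)z=\sum_{h=1}^du^{(h)}\circ\big((L_a\circ L_b)(v^{(h)}\circ z)\big),
\]
which consists of $d$ products of the first form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Run Algorithms~\ref{alg:pre} and~\ref{alg:query}, and let $\Delta=G^{\circ k}-H$. By Lemmas~\ref{lem:sketch} and~\ref{lem:correct}, $\|\Delta\|_{\max}\le1/R$ with high probability. Fix features for which this holds. The error of the output is
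\[
y-G^{\circ k}z=\Delta z'-\Delta z .
\]
Each coordinate $(\Delta z')_i$ is the average of $m$ independent variables with mean $(\Delta z)_i$ and absolute value at most $\|z\|_1/R$. By Hoeffding's inequality, except with probability $2ne^{-\ell}$, every coordinate of the error is at most
\[
\frac{\|z\|_1}{R}\sqrt{\frac{2\ell}m}\le R^{-(w+1)/2}\|z\|_1=\eps\|z\|_1 .
\]
Sampling and computing $G^{\circ k}z'$ take time $O(nm(d+\log k))$. Everything else takes time $O(kd\,nr^{w-1})$ by Lemma~\ref{lem:apply}. Finally, $m=O(\ell\eps^{-\alpha})$ and $r^{w-1}=O(k^4\ell^{10}\eps^{-\alpha})$.
\end{proof}

\begin{remark}\label{rem:rect}
The constant $w$ enters only through the cost $O(nr^{w-1})$ of the two rectangular products. By a theorem of Lotti and Romani \cite{LR83}, for every $\gamma>0$ there is an integer $h$ such that for $n=r^h$ both products take $O(r^{h+1+\gamma})$ operations. So we may use $w=2+\gamma$ whenever $n\ge r^h$. The proofs of Theorems~\ref{thm:gauss} and~\ref{thm:dist} use $r=\tO(1/\eps)$. Hence for every $\gamma>0$ there is a $\beta>0$ such that both theorems hold with $\alpha=2/3+\gamma$ when $\eps\ge n^{-\beta}$.
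\end{remark}

\section{Faster Matrix-Vector Queries for the Gaussian Kernel}\label{sec:gauss}

If $\eps<n^{-2}$, then $\eps^{-\alpha}>n$ and brute force meets our bounds. So in this section and the next we assume $\eps\ge n^{-2}$, which gives $\log(1/\eps)=O(\log n)$. We first treat points of small norm and then reduce to that case.

\begin{lemma}\label{lem:bounded}
Theorem~\ref{thm:gauss} holds if $\|x_i\|^2\le B$ for all $i$, where $B=\log^{O(1)}n$.
\end{lemma}
\begin{proof}
Let $u_i=x_i/\|x_i\|$, with $u_i=0$ if $x_i=0$, and let $G_{i,j}=\ip{u_i}{u_j}$. Put
\[
p_k(i)=e^{-\|x_i\|^2}\big(2\|x_i\|^2\big)^{k/2}/\sqrt{k!}\,.
\]
Then $p_k(i)^2$ is a Poisson probability, so $0\le p_k(i)\le1$. Expanding $e^{2\ip{x_i}{x_j}}$ gives
\[
K=\sum_{k\ge0}\diag(p_k)\,G^{\circ k}\diag(p_k).
\]
The entries of the $k$th term have absolute value at most $(2B)^k/k!$, which is at most $2^{-k}$ for $k\ge4eB$. So the terms beyond $N=\lceil4eB+\log_2(2/\eps)\rceil$ contribute at most $\eps/2$ to each entry. The term $k=0$ has rank one and is applied exactly. For $k\in[N]$ we apply Theorem~\ref{thm:core} to the vector $p_k\circ z$ with accuracy $\eps/(2N)$. The total error is at most $\eps\|z\|_1$, and $N=\log^{O(1)}n$.
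\end{proof}

The reduction uses randomly shifted grids in a Johnson--Lindenstrauss projection. The projection only decides which points are grouped together, so it introduces no distortion.

\begin{lemma}\label{lem:local}
In time $\tO(nd)$ we can compute, with high probability, a partition of $[n]$ into sets $I_1,\ldots,I_s$ with $s=O(\log n)$, and for each $h\in[s]$ points $x^h_1,\ldots,x^h_n\in\R^{d+O(\log n)}$ of squared norm $O(\log^4n)$, such that
\[
\big|K_{i,j}-e^{-\|x^h_i-x^h_j\|^2}\big|\le n^{-3}\qquad\text{for all } i\in I_h \text{ and } j\in[n].
\]
\end{lemma}
\begin{proof}
Let $\rho=\sqrt{3\ln n}$. Take a random linear map $\Pi:\R^d\to\R^p$, with $p=O(\log n)$, which with high probability preserves all distances in $X$ up to a factor of $2$ \cite{JL84}. Draw $s$ independent uniformly shifted grids in $\R^p$ of side length $8p\rho$.

Call $i$ \emph{padded} in a grid if the $\ell_\infty$ ball of radius $2\rho$ around $\Pi x_i$ lies in one cell. Each coordinate prevents this with probability $4\rho/(8p\rho)$, so $i$ is padded with probability at least $1/2$. With high probability every $i$ is padded in some grid. We put $i$ in $I_h$ for the first such grid $h$.

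Fix $h$. For each cell $C$ of grid $h$ that contains a projected point, choose $o_C\in X$ with $\Pi o_C\in C$, and draw a uniform label $\sigma_C\in\{\pm1\}^{p'}$. Here $p'\ge\rho^2$ is a large constant times $\log n$. With high probability, the labels of any two cells differ in at least $p'/4$ coordinates, so their squared distance is at least $\rho^2$. For $\Pi x_j\in C$ define
\[
x^h_j=(x_j-o_C,\ \sigma_C).
\]
Since $\|x_j-o_C\|\le16p^{3/2}\rho$, the squared norm of $x_j^h$ is $O(\log^4n)$.

Let $i\in I_h$. If $\Pi x_i$ and $\Pi x_j$ lie in the same cell, then $\|x^h_i-x^h_j\|=\|x_i-x_j\|$. Otherwise $\|\Pi x_i-\Pi x_j\|\ge2\rho$ because $i$ is padded, and so $\|x_i-x_j\|\ge\rho$. The labels give $\|x^h_i-x^h_j\|\ge\rho$ as well. Both kernel values then lie in $[0,n^{-3}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
For each $h$, apply Lemma~\ref{lem:bounded} to the points $x^h_1,\ldots,x^h_n$ and the vector $z$ with accuracy $\eps/2$, and keep the output coordinates in $I_h$. Each has error at most $(\eps/2+n^{-3})\|z\|_1\le\eps\|z\|_1$.
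\end{proof}

\section{Other Distance Functions}

\subsection{Radial Kernels}

By Schoenberg's theorem \cite{Sch38}, a continuous $f$ with $f(0)=1$ makes $f(\|x-y\|^2)$ positive semidefinite in every dimension if and only if
\begin{equation}\label{eq:mix}
f(s)=\int_{[0,\infty)}e^{-ts}\,d\mu(t)
\end{equation}
for a probability measure $\mu$. We reduce such mixtures to a few Gaussians by interpolation. We regard $f$ as fixed, and assume that its values and the moments of $\mu$ over bounded intervals are available at unit cost.

\begin{lemma}\label{lem:mix}
Let $\mu$ be a nonnegative measure of mass $O(1)$ on $[t_0,t_1]$, where $0<t_0<t_1\le2^{O(n)}t_0$, and let $F_{i,j}=\int e^{-t\|x_i-x_j\|^2}d\mu(t)$. With high probability we can compute $Fz$ to within $\eps\|z\|_1$ in every coordinate, in time $\tO(nd\,\eps^{-\alpha}\log(2t_1/t_0))$.
\end{lemma}
\begin{proof}
Cover $[t_0,t_1]$ by $O(\log(2t_1/t_0))$ intervals $[\tau,2\tau]$. On each interval, interpolate $t\mapsto e^{-ts}$ at $q$ Chebyshev nodes $\tau_1,\ldots,\tau_q$, with Lagrange polynomials $\phi_1,\ldots,\phi_q$. For every $s\ge0$, the $q$th derivative in $t$ has absolute value $s^qe^{-ts}\le q!/\tau^q$. The interpolation remainder formula therefore gives
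\[
\Big|e^{-ts}-\sum_{j=1}^q\phi_j(t)\,e^{-\tau_js}\Big|\le\frac1{\tau^q}\cdot2\Big(\frac\tau4\Big)^q=2\cdot4^{-q}\qquad\text{for } t\in[\tau,2\tau].
\]
Moreover $\sum_j|\phi_j(t)|=O(q)$ on the interval \cite{Riv90}. Take $q=O(\log n)$ large enough and integrate against $\mu$. Up to entrywise error $\eps/2$, this writes $F$ as a combination of $O(q\log(2t_1/t_0))$ Gaussian kernel matrices, with coefficients of total absolute value $O(q)$. Apply Theorem~\ref{thm:gauss} to each of them, that is, to the points $\sqrt{\tau_j}\,x_i$, with accuracy $\Theta(\eps/q)$.
\end{proof}

\begin{theorem}\label{thm:radial}
Let $f$ satisfy \eqref{eq:mix}, and suppose that all nonzero squared distances in $X$ lie in a given interval $[s_0,\Phi s_0]$ with $\Phi\ge2$. Then Theorem~\ref{thm:gauss} holds for the matrix $f(\|x_i-x_j\|^2)$, with time $\tO(nd\,\eps^{-\alpha}\log\Phi)$. For the Laplacian kernel $e^{-\|x-y\|_2}$ and the Cauchy kernel $1/(1+\|x-y\|_2^2)$, the factor $\log\Phi$ is not needed.
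\end{theorem}
\begin{proof}
If $\log\Phi>n$, use brute force. Otherwise let $t_0=\eps/(2\Phi s_0)$ and $t_1=\ln(2/\eps)/s_0$, and move the mass of $\mu$ outside $[t_0,t_1]$ to the nearer endpoint. This changes $f(s)$ by at most $\eps/2$ for $s\in\{0\}\cup[s_0,\Phi s_0]$. Now apply Lemma~\ref{lem:mix} with accuracy $\eps/2$.

For the two named kernels, $\mu$ has density $(4\pi)^{-1/2}t^{-3/2}e^{-1/(4t)}$ and $e^{-t}$ respectively. In both cases the mass outside $[\eps^2,\eps^{-2}]$ is $O(\eps)$, so we can use this interval and rescale $\eps$.
\end{proof}

\subsection{The Euclidean Distance}

\begin{lemma}\label{lem:ball}
If $\|x_i\|\le1$ for all $i$, then with high probability we can compute $Az$ to within $\eps\|z\|_1$ in every coordinate, in time $\tO(nd\,\eps^{-\alpha})$.
\end{lemma}
\begin{proof}
For $s=\|x_i-x_j\|^2\in[0,4]$ we use the identity
\[
2\sqrt{\pi s}=\int_0^\infty(1-e^{-ts})\,t^{-3/2}\,dt
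\]
and split the integral in three. The range $t>\eps^{-2}$ contributes at most $2\eps$ and is dropped. The range $1\le t\le\eps^{-2}$ contributes a constant minus a mixture of Gaussians of mass at most $2$, which Lemma~\ref{lem:mix} handles. The range $t<1$ contributes
\[
\sum_{k\ge1}\frac{(-1)^{k+1}4^k}{k!\,(k-1/2)}\Big(\frac s4\Big)^k .
\]
The coefficients of $(s/4)^k$ have total absolute value $O(1)$, and those beyond some $k=O(\log n)$ have total absolute value at most $\eps$. Moreover $s/4=\ip{u_i}{v_j}$ for
\[
u_i=\tfrac12\big(\|x_i\|^2,\,1,\,\sqrt2x_i\big),\qquad v_j=\tfrac12\big(1,\,\|x_j\|^2,\,-\sqrt2x_j\big),
\]
and these vectors have norm at most $1$. So Theorem~\ref{thm:core} handles each remaining power. The total error is $O(\eps)\|z\|_1$, and we rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Assume $\|z\|_1=1$ and put $D(x)=\sum_j|z_j|\,\|x-x_j\|$, so that $(A|z|)_i=D(x_i)$.

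We first choose an origin. Let $x^*$ minimize $D$ over $X$. If $j$ is drawn with probability $|z_j|$, then $\E D(x_j)\le2D(x^*)$ by the triangle inequality. So the best of $O(\log n)$ such samples has value at most $4D(x^*)$ with high probability. Translate this point to $0$. Since $\|x_i\|\le D(x_i)+D(0)$, we have
\begin{equation}\label{eq:center}
\|x_i\|+D(0)\le9D(x_i)\qquad\text{for all } i.
\end{equation}
If $D(0)=0$, then $(Az)_i=\|x_i\|\sum_jz_j$ exactly. Otherwise scale the points so that $D(0)=\sum_j|z_j|\,\|x_j\|=1$.

Next we dispose of far points. For a row with $\|x_i\|\ge1/\eps$, output $\|x_i\|\sum_jz_j$. Its error is at most $D(0)=1\le\eps\|x_i\|$. In the other rows, replace $A_{i,j}$ by $\|x_j\|$ for all columns with $\|x_j\|\ge\eps^{-2}$. These columns have total weight $\sum|z_j|\le\eps^2$, so the replacement costs at most $\eps^2\|x_i\|\le\eps$.

Divide the points of norm less than $\eps^{-2}$ into $O(\log n)$ classes. Class $0$ has $\|x\|\le1$, and class $a\ge1$ has $2^{a-1}<\|x\|\le2^a$. Let $z^{(b)}$ be the restriction of $z$ to class $b$. For each pair $(a,b)$, scale these two classes by $2^{-\max(a,b)}$, pad to $n$ points with zero weights, and apply Lemma~\ref{lem:ball} to $z^{(b)}$. After we undo the scaling and sum over $b$, a row $i$ of class $a$ has error at most
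\[
\eps\sum_b(2^a+2^b)\|z^{(b)}\|_1\le\eps\Big(1+2\|x_i\|+\sum_j|z_j|\big(1+2\|x_j\|\big)\Big)=\eps\big(2\|x_i\|+4\big).
\]
In all cases the error is at most $5\eps(\|x_i\|+1)$, which is at most $45\eps D(x_i)$ by \eqref{eq:center}. Rescaling $\eps$ finishes the proof.
\end{proof}

\subsection{A Lower Bound for \texorpdfstring{$\ell_\infty$}{L-Infinity}}

The Orthogonal Vectors problem asks whether two sets of $N$ vectors in $\{0,1\}^d$ contain an orthogonal pair. It is conjectured to admit no $N^{2-\Omega(1)}\poly(d)$ time algorithm. The reduction of \cite{IS22} shows that our speedup does not extend to all norms.

\begin{proposition}\label{prop:linf}
If the guarantee of Theorem~\ref{thm:dist} can be achieved for the $\ell_\infty$ distance matrix in time $\tO(n\eps^{-\beta})\poly(d)$, then Orthogonal Vectors can be solved in time $\tO(N^{1+\beta})\poly(d)$.
\end{proposition}
\begin{proof}
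We may assume that all vectors are nonzero. As in \cite{IS22}, map the coordinates of the first set by $0\mapsto1/2$, $1\mapsto0$, and those of the second set by $0\mapsto1/2$, $1\mapsto1$. A pair from different sets is then at $\ell_\infty$ distance $1/2$ if it was orthogonal, and at distance $1$ otherwise. Let $z$ be the indicator of the second set. A row of the first set has value $N$ if its vector is in no orthogonal pair, and at most $N-1/2$ otherwise. Accuracy $\eps=1/(5N)$ tells these cases apart.
\end{proof}

\section{Applications of Matrix-Vector Products}\label{sec:apps}

We now prove Theorem~\ref{thm:solve}. A plain iterative method could need $\sqrt{n/\lambda}$ accurate products, which would erase our gain. Instead we precondition $K+\lambda I$ with a more strongly regularized system. That system is solved many times, but it tolerates coarser and cheaper products. The savings outweigh the repetitions because $\alpha>1/2$.

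\subsection{Preliminary Tools}

We use two properties of $K$. First, $0\preceq K\preceq nI$. Second, by Theorem~\ref{thm:gauss} with $\eps=\delta/n$, for $\delta\le n/2$ we can compute $Kz$ to within $\delta\|z\|$ in Euclidean norm in time
\begin{equation}\label{eq:cost}
\tO\big(nd\,(n/\delta)^\alpha\big).
\end{equation}
We call this a \emph{$\delta$-product}. Every product uses fresh randomness and we compute polynomially many, so we may assume that all of them meet their guarantee. The kernels of Theorem~\ref{thm:radial} have the same two properties, so the proof applies to them as well, with the same factor $\log\Phi$.

A \emph{$\xi$-solver} for a positive definite $M$ is a procedure which, given $b$, returns $v$ with $\|v-M^{-1}b\|_M\le\xi\|b\|_{M^{-1}}$. Note that $\|b\|_{M^{-1}}=\|M^{-1}b\|_M$.

Let $\mathsf T_t$ and $\mathsf U_t$ be the Chebyshev polynomials of the first and second kind. Both satisfy the recurrence $p_{t+1}(y)=2yp_t(y)-p_{t-1}(y)$, and on $[-1,1]$ we have $|\mathsf T_t|\le1$ and $|\mathsf U_t|\le t+1$. For $0<\theta<1$, their generating function \cite{Riv90} gives
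\begin{equation}\label{eq:cheb}
\frac1{1-\theta y}=\sum_{t\ge0}a_t\mathsf T_t(y),\qquad a_0=\frac1\sigma,\qquad a_t=\frac2\sigma\Big(\frac{1-\sigma}{1+\sigma}\Big)^{t/2}\quad(t\ge1),
\end{equation}
where $\sigma=\sqrt{1-\theta^2}$. We fix the parameters
\[
\kappa=2^{\lceil\sqrt{\log n}\rceil},\qquad q=\lceil\sqrt\kappa\ln(32\kappa)\rceil\le\kappa,\qquad\zeta=\frac1{40\kappa^3}.
\]

\subsection{Kernel Linear Systems}

\begin{lemma}\label{lem:precond}
Let $M=K+\lambda I$ and $P=K+\kappa\lambda I$. A $\frac14$-solver for $M$ can be implemented with $q+1$ calls to a $\zeta$-solver for $P$ and $O(nq)$ further operations.
\end{lemma}
\begin{proof}
Let $Y=\kappa\lambda P^{-1}$ and $\theta=1-1/\kappa$, so that $M=P(I-\theta Y)$. The matrix $Y$ is symmetric, commutes with $P$, and has eigenvalues in $(0,1]$. Put $g=P^{-1}b$ and $\beta=\|g\|_P$. By \eqref{eq:cheb},
\[
M^{-1}b=\sum_{t\ge0}a_t\mathsf T_t(Y)\,g .
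\]
Taking $y=1$ in \eqref{eq:cheb} gives $\sum_ta_t=\kappa$. Since $\sigma\ge\kappa^{-1/2}$, we have $a_t\le2\sqrt\kappa\,e^{-t/\sqrt\kappa}$, and hence $\sum_{t>q}a_t\le2\kappa e^{-q/\sqrt\kappa}\le1/16$.

One call to the solver for $P$ computes $Yv$ with error at most $\zeta\kappa\lambda\|v\|_{P^{-1}}\le\zeta\|v\|_P$ in the $P$-norm. We compute $g_0$ with $\|g_0-g\|_P\le\zeta\beta$, and then
\[
g_1=Yg_0+h_1,\qquad g_{t+1}=2Yg_t-g_{t-1}+h_{t+1},
\]
where the solver errors $h_t$ satisfy $\|h_t\|_P\le2\zeta\|g_{t-1}\|_P$. Unrolling the recurrence gives
\[
g_t=\mathsf T_t(Y)g_0+\sum_{s=1}^t\mathsf U_{t-s}(Y)h_s .
\]
We claim that $\|g_t-\mathsf T_t(Y)g\|_P\le5\zeta q^2\beta\le\beta$ for all $t\le q$. This holds for $t=0$. If it holds below $t$, then $\|g_s\|_P\le2\beta$ for $s<t$, and so
\[
\|g_t-\mathsf T_t(Y)g\|_P\le\zeta\beta+4\zeta\beta\cdot\frac{t(t+1)}2\le5\zeta q^2\beta .
\]
We return $v=\sum_{t\le q}a_tg_t$. It satisfies $\|v-M^{-1}b\|_P\le(1/16+5\zeta\kappa q^2)\beta\le\beta/4$. Finally, $M\preceq P$ implies $\|\cdot\|_M\le\|\cdot\|_P$ and $\beta=\|b\|_{P^{-1}}\le\|b\|_{M^{-1}}$.
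\end{proof}

\begin{lemma}\label{lem:refine}
Let $M=K+\lambda I$ and $\xi\le1/2$. A $\xi$-solver for $M$ can be implemented with $\lceil\log_2(2/\xi)\rceil$ rounds. Each round uses one call to a $\frac14$-solver for $M$, one $(\lambda\xi/8)$-product, and $O(n)$ further operations.
\end{lemma}
\begin{proof}
Let $v^*=M^{-1}b$ and $\beta=\|v^*\|_M$, and start from $v_0=0$. In round $t$, compute $b-Mv_t$ using the approximate product, apply the $\frac14$-solver to the result, and add its output to $v_t$ to obtain $v_{t+1}$.

Write $\epsilon_t=\|v^*-v_t\|_M$. The computed residual is $M(v^*-v_t)+\nu$ with $\|\nu\|\le(\lambda\xi/8)\|v_t\|$. Since $M\succeq\lambda I$,
\[
\|\nu\|_{M^{-1}}\le\tfrac\xi8\|v_t\|_M\le\tfrac\xi8(\beta+\epsilon_t).
\]
The guarantee of the solver then gives
\[
\epsilon_{t+1}\le\|\nu\|_{M^{-1}}+\tfrac14\big(\epsilon_t+\|\nu\|_{M^{-1}}\big)\le\tfrac12\epsilon_t+\tfrac14\xi\beta .
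\]
As $\epsilon_0=\beta$, we get $\epsilon_t\le2^{-t}\beta+\xi\beta/2$. This is at most $\xi\beta$ after the stated number of rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
Let $\lambda_j=\kappa^j\lambda$, and let $J$ be the least index with $\lambda_J\ge n/\zeta$. Then $1\le J=O(\sqrt{\log n})$. Since $K\preceq nI$, the map $b\mapsto b/\lambda_J$ is a $\zeta$-solver for $K+\lambda_JI$. For $j=J-1,\ldots,1$, Lemmas~\ref{lem:precond} and~\ref{lem:refine} build a $\zeta$-solver for $K+\lambda_jI$ from the solver at level $j+1$. At level $0$ they build a $\xi$-solver for $M$ in the same way. All the products used have $\delta\le n/8$.

A call at level $j<J$ makes $O(q\log n)\le\kappa^{2/3}\le\kappa^\alpha$ calls at level $j+1$. Hence there are at most $\kappa^{j\alpha}$ calls at level $j$. We charge the $O(n)$ vector operations that accompany a call to that call. By \eqref{eq:cost}, level $0$ costs $\tO(nd\,(n/(\lambda\xi))^\alpha)$, and each level $1\le j<J$ costs
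\[
\kappa^{j\alpha}\cdot\tO\Big(nd\Big(\frac n{\kappa^j\lambda\zeta}\Big)^\alpha\Big)=\tO\Big(nd\Big(\frac n{\lambda\zeta}\Big)^\alpha\Big).
\]
Level $J$ costs $O(n\kappa^{J\alpha})$, and $\kappa^J<\kappa n/(\lambda\zeta)$. Since $\kappa$ and $1/\zeta$ are $n^{o(1)}$, the total is $n^{1+o(1)}d\,(n/(\lambda\xi))^\alpha$.
\end{proof}

\section{How Far Do These Techniques Go?}

Our gain comes from treating many points at once, so it does not give a faster data structure for queries that arrive one at a time. The bounds are asymptotic, and we have not studied numerical stability or practical performance.

We also do not settle the whole range of accuracies. Our algorithm stops being subquadratic at $\eps=n^{-1/\alpha}$, which would be $n^{-3/2}$ if $w=2$. The known conditional lower bounds leave open whether every fixed accuracy $n^{-C}$ admits time $n^{2-\delta}\poly(d)$ for some $\delta>0$ depending on $C$.

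The correction step is not the obstacle, because it can be repeated. Put $H^{(1)}_s=L_s$ and
\[
H^{(T)}_s=L_s+\sum_{t=1}^sH^{(T-1)}_{s-t}\circ E_t .
\]
By \eqref{eq:tele} and induction on $T$, we have $\|G^{\circ s}-H^{(T)}_s\|_{\max}\le(k\eta)^T$ for all $s\le k$. So for polylogarithmic $k$, using $r=n^{0.01}$ features and a constant $T$ reaches any inverse polynomial accuracy. The matrix $H^{(T)}_k$ is a signed sum of at most $(2k+1)^T$ entrywise products, each of at most $2T$ matrices of rank at most $\max(r,d)$. What is missing is a truly subquadratic algorithm for applying an entrywise product of a constant number of such matrices. Counting hypercliques is a special case of this problem, and it was recently done faster than brute force \cite{ALP26,Fis26,CIMY26}. We do not know how to extend those algorithms to general low-rank factors.

\end{document}
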